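\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs,geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\ep}{\epsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\vp}{\varpi}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{main}{Main Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}

\title[Highest waves with compact vorticity]{Water waves of greatest height with compactly supported vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct two-dimensional solitary gravity waves of greatest height whose vorticity is smooth and compactly supported inside the fluid. Such a wave exists for every Froude number $F\ge\sqrt2$, a range that contains no irrotational solitary wave. Its crest is a corner of $120^\circ$ standing $F^2/2$ depths above the undisturbed level, and for large $F$ its profile overhangs. For every $F>1$ we also obtain a global continuum of waves with smooth compactly supported vorticity, and we determine the ways in which it can end.
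\end{abstract}

\maketitle

\section{Introduction}

Consider a layer of fluid governed by the incompressible Euler equations
\[
\partial_t\mathbf v+(\mathbf v\cdot\nabla)\mathbf v+\nabla P+g\mathbf e_2=0,\qquad \nabla\cdot\mathbf v=0 .
\]
It rests on the flat bed $\{y=0\}$ and is bounded above by a free surface, which moves with the fluid and on which $P=0$. A \emph{solitary wave} is a solution that translates at constant speed into water that is at rest at infinity. We take this speed and the depth at infinity as units, so that $g=F^{-2}$, where $F$ is the Froude number. By Bernoulli's law, the speed of the fluid relative to the wave equals $\sqrt{2g(H-y)}$ on the surface, where
\[
H:=1+F^2/2 .
\]
No wave can rise above the level $H$. One that reaches it is called \emph{extreme}, or a wave of greatest height. We are concerned with large waves, and with extreme waves in particular, that carry \emph{smooth, compactly supported vorticity}.

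Without vorticity, the picture is classical. Amick and Toland \cite{AT} continued the small solitary waves up to an extreme wave. Amick, Fraenkel and Toland \cite{AFT} and Plotnikov \cite{Pl} proved that its crest is a corner of $120^\circ$. These waves are graphs and satisfy $F<\sqrt2$ \cite{KP}, so their amplitude is less than the depth. For vorticity that is spread along unbounded streamlines, extreme waves were studied in \cite{Vv,KL}, and large solitary waves in \cite{HW,CWZ}. Smooth overhanging waves with constant vorticity were found in \cite{HuW,DPMW,CH}. An overhanging profile with a corner at the crest is among the limiting shapes envisaged by Constantin, Strauss and Varvaruca \cite{CSV}. To our knowledge, no such wave has been shown to exist for any vorticity.

Shatah, Walsh and Zeng \cite{SWZ} constructed small capillary-gravity waves on deep water that carry a point vortex or a small vortex patch, and they continued the periodic point vortex waves globally. They left two questions open. Is there a global theory when the vorticity is a function, rather than a point mass? Can the theory of waves with localized vorticity be taken as far as the irrotational one? Further results on localized vorticity appear in \cite{Va,CWW,EWZ,SlWZ}. The work closest to ours is that of Chen, Varholm, Walsh and Wheeler \cite{CVWW}. For each $F>1$ they obtain a global curve of solitary gravity waves in finite depth with one point vortex, and they replace the vortex by a small hollow core at nondegenerate solutions. Du and Zou \cite{DZ} continue solitary capillary-gravity waves with a point vortex, and insert small smooth cores along compact regular arcs of their curve. In both works the finite cores are perturbations of a point vortex, and neither produces an extreme wave.

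We answer the two questions for gravity waves in finite depth. Here is a summary of the results; see Section \ref{sec:frame} for the full statements.

\begin{main}
\begin{enumerate}
\item For every $F\ge\sqrt2$ there is a solitary wave of greatest height whose vorticity is smooth, nonzero, and compactly supported in the interior of the fluid. Its crest is a corner of $120^\circ$.
\item If $F$ is large, this wave overhangs.
\item For every $F>1$, a continuum of solitary waves with smooth compactly supported vorticity issues from the uniform flow. Along it, either
\begin{itemize}
\item the waves converge to a wave of greatest height with nonzero vorticity,
\item the vorticity comes arbitrarily close to the surface, or
\item $F<\sqrt2$, and the waves converge to a nontrivial irrotational wave.
\end{itemize}
\end{enumerate}
\end{main}

In particular, a current that is uniform at infinity supports extreme waves whose amplitude is an arbitrarily large multiple of the depth.

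We write the problem as an equation of Nekrasov type for the surface, coupled to a semilinear equation for the vorticity, and we work in a cone of monotone functions. The use of a cone follows \cite{KN,AT}. Monotonicity in conformal variables, and its use in excluding fronts, also appear in \cite{CVWW}. The fluid cannot pinch off at a neck, because the neck has to carry the weight of the water above it. As long as the vorticity is under control, the only way to lose compactness is therefore to form a Stokes corner.

Part (1) is not obtained by following a branch. We count \emph{all} waves at the given Froude number by means of the fixed point index, and vary the size $\ep$ of the vortex cores. For large $\ep$ only the uniform flow exists, and the count is $1$. For small $\ep$ we show that every core lies either near the bed or near the crest, in conformal variables. Inserting a small vortex at the bed then reverses the index of whatever lies above it, and the count is $0$. The discrepancy forces an extreme wave. Heuristically, for large $F$ this wave should be a tall column of eddies, but the proof does not need its shape.

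We do not treat surface tension or infinite depth. We also do not decide which alternative in part (3) occurs, or whether the wave of part (1) lies at the end of that continuum.

Section \ref{sec:frame} sets up the fixed point problem. Section \ref{sec:apriori} contains the a priori estimates and the analysis of limiting waves, and Section \ref{sec:small} deals with small cores. Parts (1) and (2) are proved in Section \ref{sec:extreme}, and part (3) in Section \ref{sec:global}. The results that we quote, and a list of notation, are in the appendix.

\section{Framework and main theorems}\label{sec:frame}

\noindent{\bf Stream function.}
Let $\Omega$ be the fluid domain in the moving frame and $S$ its free surface. Write the relative velocity as $(\psi_y,-\psi_x)$, and let $\omega$ be the vorticity. Then
\begin{equation}\label{eq:psi}
-\Delta\psi=\omega\ \text{ in }\Omega,\qquad \psi=1\ \text{ on }\{y=0\},\qquad \psi=0,\quad|\nabla\psi|^2=2g(H-y)\ \text{ on }S .
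\end{equation}
As $|x|\to\infty$, we require that $y\to1$ on $S$ and $\nabla\psi\to(0,-1)$.

Fix $\mu>1$ and a nondecreasing $f\in C^\infty(\R)$ such that, for some $A\ge1$,
\[
f=0\ \text{ on }(-\infty,0],\qquad f(t)>0\quad\text{and}\quad A^{-1}t-A\le f(t)\le At\quad\text{for }t>0 .
\]
An example is $f(t)=te^{-1/t}$. For $\ep>0$ put
\[
\gamma_\ep(t):=\frac1\ep f\Big(\frac{t-\mu}{\ep}\Big).
\]
The vorticity will vanish outside the \emph{core} $D:=\{\psi>\mu\}$, whose closure is compact in $\Omega$. On each component of $D$ it will equal $\gamma_\ep(\psi)$ for some $\ep$. Set $\Gamma:=\int_\mu^\psi\gamma_\ep$ on that component, and $\Gamma:=0$ outside $D$. A solution of \eqref{eq:psi} then solves the Euler equations, with pressure
\[
P=g(H-y)-\tfrac12|\nabla\psi|^2-\Gamma .
\]

All of our waves are even in $x$, approach the uniform flow exponentially fast, and satisfy $\Omega=\{y>0,\ |x|<\ell(y)\}$ for a function $\ell$ that is infinite for $y\le1$. We denote the height of the crest by $h$. A wave is \emph{regular} if $S$ is smooth and $h<H$. It is \emph{extreme} if $h=H$ and $S$ is a simple curve, smooth except at $(0,H)$, where two $C^1$ arcs meet at an angle of $120^\circ$. It \emph{overhangs} if $\ell'>0$ somewhere.

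\begin{theorem}[Waves of greatest height]\label{thm:extreme}
There are absolute constants $C_0$ and $F_0$ with the following properties. Let $F\ge\sqrt2$ and $\mu\ge C_0F^2$.
\begin{itemize}
\item[(i)] Problem \eqref{eq:psi} has an extreme solution with $0\not\equiv\omega\in C_c^\infty(\Omega)$. For some $0<\ep_1\le\ep_2$ and $y_*>0$, its vorticity is $\gamma_{\ep_1}(\psi)$ for $y<y_*$ and $\gamma_{\ep_2}(\psi)$ for $y>y_*$.
\item[(ii)] If $F\ge F_0$, this wave overhangs.
\end{itemize}
\end{theorem}

\begin{theorem}[Global bifurcation]\label{thm:global}
Let $F>1$ and $\mu>1$. There is a connected set $\mathscr C$ of regular waves with $\omega=\gamma_\ep(\psi)\not\equiv0$, where $\ep>0$ varies. It contains a sequence along which $\ep\to0$, the core shrinks to the origin, $\int\omega\to0$, and the waves tend to the uniform flow. It also contains a sequence along which one of the following holds:
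\begin{itemize}
\item[(i)] $\ep\to\ep_*>0$, and the waves converge to an extreme wave with $\omega=\gamma_{\ep_*}(\psi)\not\equiv0$;
\item[(ii)] $\ep\to0$ and $\dist(D,S)\to0$; or
\item[(iii)] $\ep\to0$, the core shrinks to the origin, and the waves converge to a nontrivial irrotational wave, regular or extreme. This can only happen if $F<\sqrt2$.
\end{itemize}
\end{theorem}

Connectedness refers to the space $\R\times E$ defined below, and convergence is meant as in Proposition \ref{prop:compact}.

\medskip
\noindent{\bf Conformal variables.}
Let $\Sigma:=\R\times(0,1)$, with coordinate $\zeta=\xi+i\eta$, and let $\Sigma^+:=\Sigma\cap\{\xi>0\}$. We call a function \emph{bell-shaped} if it is even in $\xi$ and nonincreasing in $|\xi|$. Let $G$ be the Dirichlet Green's operator of $\Sigma$. For a source $\vp$ and $V=G\vp$, put
\begin{equation}\label{eq:qb}
q(\xi):=1-V_\eta(\xi,1)=1+\int_\Sigma\Pi(\xi-\xi',\eta')\vp(\zeta'),\qquad
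b(\xi):=V_\eta(\xi,0)=\int_\Sigma\Pi(\xi-\xi',1-\eta')\vp(\zeta'),
\end{equation}
where
\[
\Pi(\xi,\eta)=\frac{\sin\pi\eta}{2(\cosh\pi\xi+\cos\pi\eta)} .
\]
If $\vp\ge0$ is bell-shaped, so are $V$, $q$ and $b$. We also write $\kappa:=\int_\Sigma\vp$ and $I:=\int_\Sigma\eta\vp=\int_\R(q-1)$.

Given an odd, exponentially decaying function $\rho$, let $\tau$ be the bounded harmonic function in $\Sigma$ with
\[
\tau_\eta(\xi,0)=0,\qquad \tau(\xi,1)=\int_{|\xi|}^\infty\rho .
\]
Define $\vt$ by $\vt_\xi=\tau_\eta$, $\vt_\eta=-\tau_\xi$ and $\vt(\xi,0)=0$. By the Fourier transform,
\begin{equation}\label{eq:K}
\vt(\xi,1)=(\CK*\rho)(\xi)=\int_0^\infty[\CK(\xi-t)-\CK(\xi+t)]\rho(t)\,dt,\qquad \CK(\xi):=\frac1\pi\log\coth\frac{\pi|\xi|}4 .
\end{equation}
The bracket is positive for $\xi,t>0$, and $\int\CK(\xi)e^{s\xi}d\xi=s^{-1}\tan s$ for $|s|<\pi/2$. If $\rho\ge0$ on $(0,\infty)$, then $\tau\ge0$ is bell-shaped and $\vt\ge0$ in $\Sigma^+$. The fluid domain will be the image of $\Sigma$ under the map $Z=X+iY$ given by
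\[
Z'=e^{\tau-i\vt},\qquad Z(0)=0 .
\]

\medskip
\noindent{\bf The fixed point problem.}
Fix $F>1$, and choose $\sigma\in(0,1/2)$ with $g\tan2\sigma<2\sigma$. Let $E$ be the space of triples $\mathbf x=(\rho,V_1,V_2)$, where $\rho\in C(\R)$ is odd, and $V_1,V_2\in C^1(\overline\Sigma)$ are even in $\xi$ and vanish on $\partial\Sigma$. The $C^0$ and $C^1$ norms are taken with the weight $e^{\sigma|\xi|}$. Let $\mathcal P\subset E$ be the closed cone where $\rho\ge0$ on $(0,\infty)$ and $V_1,V_2$ are bell-shaped.

For $\mathbf x\in\mathcal P$ and parameters $0<\ep_1\le\ep_2$, put $V:=V_1+V_2$, $\Psi:=1-\eta+V$, $k:=e^{2\tau}$, and
\[
\vp_1:=1_{\{\eta<1/2\}}k\gamma_{\ep_1}(\Psi),\qquad \vp_2:=1_{\{\eta>1/2\}}k\gamma_{\ep_2}(\Psi),\qquad \vp:=\vp_1+\vp_2 .
\]
Let $q$ be given by the integral in \eqref{eq:qb}. With $\vt$ evaluated at $\eta=1$, define
\begin{equation}\label{eq:T}
U(\xi)^3:=1-3g\int_{|\xi|}^\infty q\sin\vt,\qquad
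\CT(\mathbf x):=\Big(-\frac{q'}q+\frac{gq\sin\vt}{U^3},\ G\vp_1,\ G\vp_2\Big).
\end{equation}
We study $\CT$ on the relatively open set $\CO:=\{\mathbf x\in\mathcal P:\ \max\vt<\pi,\ U(0)>0\}$.

\begin{lemma}\label{lem:index}
$\CT$ maps $\CO$ continuously into $\mathcal P$. On bounded sets where $U(0)$ is bounded away from zero, it is the sum of a compact map and a linear contraction. The trivial fixed point $0$ is isolated and has index $1$.
\end{lemma}

\begin{proof}
The $\vp_j$ are nonnegative and bell-shaped, so $\CT(\mathbf x)\in\mathcal P$. On a bounded subset of $E$ they are bounded, and they are supported in $\{V\ge\mu-1\}$, which stays in a compact subset of $\Sigma$. Hence $G\vp_j$ and $q-1$ are bounded in $C^{1,1/2}$ with weight $e^{\pi|\xi|}$. The first component of $\CT$ differs from $g\CK*\rho$ by a function that is bounded in $C^{1/2}$ with weight $e^{2\sigma|\xi|}$. These terms are compact, and $g\CK*$ has norm at most $g\sigma^{-1}\tan\sigma<1$. Near $0$ we have $\vp=0$, so $\|\CT\mathbf x\|\le\lambda\|\mathbf x\|$ with $\lambda<1$.
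\end{proof}

The fixed point index recalled in the appendix is therefore available. Let
\[
\CB:=\R\times[3/8,5/8].
\]
We call a fixed point of $\CT$ \emph{admissible} if $\max\vt\le\pi$, $U(0)>0$, and either $\ep_1=\ep_2$ or $\Psi\le\mu$ on $\CB$. In both cases $\vp$ is smooth.

\begin{lemma}\label{lem:wave}
A nonzero admissible fixed point satisfies $0<\vt<\pi$ for $\xi>0$, $0<\eta\le1$. The map $Z$ is injective on $\overline\Sigma$. The pair $\Omega=Z(\Sigma)$, $\psi=\Psi\circ Z^{-1}$ is a regular wave, with surface speed $U$ and with $\psi_x\le0$ for $x>0$.
\end{lemma}

\begin{proof}
Bootstrapping in \eqref{eq:K} and \eqref{eq:T} shows that $\rho$, $\tau$, $\vt$ and $\Psi$ are smooth. The first equation reads $\rho=(\log U-\log q)'$. So on $\eta=1$,
\begin{equation}\label{eq:bern}
e^\tau=q/U,\qquad (U^2/2)'=ge^\tau\sin\vt=-gY_\xi .
\end{equation}
This is Bernoulli's condition. Also $\rho\not\equiv0$, since otherwise $q\equiv1$ and $\vp=0$. Thus $\vt>0$ for $\xi,\eta>0$, and $\tau_\xi<0$ in $\Sigma^+$.

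Let $N:=-e^{-\tau}(\Psi_\xi\cos\vt+\Psi_\eta\sin\vt)$. This is $-\psi_x$ expressed in local conformal coordinates. It vanishes on the bed, on the axis and at infinity, and it equals $U\sin\vt\ge0$ on $\eta=1$. With $B:=-V_\xi\ge0$ and $c:=k\gamma_{\ep_j}'(\Psi)\ge0$, we have in $\Sigma^+$
\[
-\Delta N=cN,\qquad -\Delta B=cB-2\tau_\xi\vp .
\]
We claim that $N\ge0$. This is clear if $\vp=0$. Otherwise Hopf's lemma gives $B\ge c_1\xi$ on the compact set $Q:=\supp c\cap\{\xi\ge0\}$, for some $c_1>0$. So there is a least $t\ge0$ such that $N+tB\ge0$ on $Q$. By the maximum principle, $N+tB\ge0$ in all of $\Sigma^+$. If $t>0$, this function is superharmonic and not harmonic. It is then at least $c_2\xi$ on $Q$ with $c_2>0$, contrary to the choice of $t$. This proves the claim, and it follows that $N$ is superharmonic and positive.

Suppose that $\vt(\xi_0,1)=\pi$. Then $N=0$ at this point, so $N_\eta<0$ there. Near it, $N=|\nabla\psi|\sin\beta$, where $\beta$ is a harmonic conjugate of $\pm\log|\nabla\psi|$. Since $U'(\xi_0)=0$ by \eqref{eq:bern}, we get $\beta_\eta=0$ and hence $N_\eta=0$. This contradiction shows that $\vt<\pi$.

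Now $\im Z'<0$ for $\xi,\eta>0$, and $Z'>0$ on the bed and the axis. Integration of $Z'$ along segments shows that $Z$ is injective on the convex set $\overline{\Sigma^+}$. Moreover $X_\eta=-Y_\xi>0$ gives $X>0$ for $\xi>0$. By symmetry, $Z$ is injective on $\overline\Sigma$. Finally, $Y(\cdot,1)$ decreases strictly from $h$ to $1$, so $\Omega$ has the stated form.
\end{proof}

From now on, ``regular wave'' means an admissible fixed point. Such a wave satisfies $U\le1\le q$, $|Z'|\ge1$ and $\eta\le Y\le H$. It overhangs exactly when $\max\vt>\pi/2$.

\section{A priori estimates and limiting waves}\label{sec:apriori}

Constants may depend on $F$, $f$ and $\mu$, unless they are called absolute.

\subsection{The conformal map and the position of the core}

\begin{lemma}\label{lem:conf}
Every regular wave satisfies the following, with absolute constants.
\begin{itemize}
\item[(a)] $|\nabla\tau|\le C/(1-\eta)$, and with $r:=\min\{1,\max\{|\xi|,1-\eta\}\}$,
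\[
e^{\tau(\zeta)}\le e^\pi e^{\tau(0,1-r)}\le e^\pi\,\frac{h-Y(0,1-r)}{r}.
\]
\item[(b)] $\int_{\xi-1}^\xi V(s,\eta)\,ds\le C(q(\xi)-1)$. Hence $V(\xi,\eta)\le C(q(\xi)-1)\le CH$ for $\xi\ge1$.
\item[(c)] If $F\ge\sqrt2$, $\mu\ge C_0F^2$ and $C_0$ is large, then $\supp\vp\subset\{|\xi|\le1\}$ and $I\le CH$.
\end{itemize}
\end{lemma}

\begin{proof}
The gradient bound follows from $|\vt|\le\pi$, after odd reflection across the bed. For $\eta\ge1-r$, monotonicity and the equation $\tau_\eta=\vt_\xi$ give
\[
\tau(r,\eta)\le\frac1{2r}\int_{-r}^r\tau(s,\eta)\,ds=\frac1{2r}\int_{-r}^r\tau(s,1-r)\,ds+\frac1r\int_{1-r}^\eta\vt(r,t)\,dt\le\tau(0,1-r)+\pi .
\]
On the axis, $Y_\eta=e^\tau$ is nondecreasing in $\eta$, because $\vt_\xi\ge0$ there. This proves (a). Part (b) follows from \eqref{eq:Gavg}, together with $q\le e^{\tau(\cdot,1)}$ and (a). Since $V\ge\mu-1$ on $\supp\vp$, it implies the first claim in (c). For the second, (a) gives $\int_0^2q\le CH$ and $q(2)\le CH$, while $q-1$ decays exponentially for $\xi\ge2$.
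\end{proof}

We need two forms of the balance of momentum. The \emph{flow force} is the same across every curve that joins the bed to the surface:
\begin{equation}\label{eq:force}
\int(P+\psi_y^2)\,dy+\psi_x\psi_y\,dx=1+g/2 .
\end{equation}
For $1<t<h$, the weight of the fluid above the level $t$ is carried by the section at that level:
\begin{equation}\label{eq:weight}
g\,|\Omega\cap\{y>t\}|=\int_{-\ell(t)}^{\ell(t)}(P+\psi_x^2)(x,t)\,dx .
\end{equation}
We also need a gradient bound. Suppose that $\psi$ is harmonic in a disk $B_d(z)\subset\Omega$ that touches $S$ at a smooth point. Harnack's inequality shows that $|\nabla\psi|\ge\psi(z)/(2d)$ at the point of contact, where $|\nabla\psi|\le1$. Therefore
\begin{equation}\label{eq:grad}
|\nabla\psi(z)|\le2\psi(z)/d\le4 .
\end{equation}

\begin{lemma}\label{lem:core}
Consider a regular wave with $D\ne\emptyset$, and let $\delta:=\dist(D,S)$.
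\begin{itemize}
\item[(a)] $\delta\ge c/\log(2+1/\ep_2)$.
\item[(b)] For each $\delta_0>0$ there is $\delta'>0$ such that $\delta\ge\delta_0$ implies $\supp\vp\subset\{\eta\le1-\delta'\}$.
\item[(c)] If $\ep_1=\ep_2=\ep$, then $\ep\le\sqrt A\,H/\pi$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) We may assume that $\delta\le1/8$. Let $z\in\overline D$ be closest to $S$. As $|Z'|\ge1$, the disk $B_\delta(z)$ corresponds to points with $\eta>1/2$, so $0\le-\Delta\psi\le A\ep_2^{-2}\psi$ in it. By Harnack's inequality, $\psi\ge c$ on $B_r(z)$, where $r=\min\{\delta,\ep_2\}/2$. Comparison with a logarithm gives $|\nabla\psi|\ge c/(\delta\log(\delta/r))$ where $B_\delta(z)$ touches $S$. Since $U\le1$, this proves (a).

(b) Assume that $\delta_0\le1$. Because $\psi_x\le0$ for $x>0$, a highest point of $\overline D$ has the form $(0,y_1)$. For $1<t\le y_1$, the left side of \eqref{eq:weight} is at least $g\pi\delta_0^2/2$. If $\ell(t)\le\delta_0/2$, then \eqref{eq:grad} applies on the whole section, and the right side is at most $17\ell(t)$. Thus $\ell(t)\ge c(\delta_0)$ in either case, and $\Omega$ contains a rectangle $\{|x|<c,\ 0<y<y_1+c\}$. Viewed as a function on $\Omega$, the coordinate $1-\eta$ is positive and harmonic, and it equals $1$ on the bed. As $y_1\le H$, it is at least $\delta'>0$ on the axis up to height $y_1$. Since $\vp$ is bell-shaped, (b) follows.

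(c) The function $w=(\psi-\mu)_+$ satisfies $\int|\nabla w|^2\le A\ep^{-2}\int w^2\le A\ep^{-2}(H/\pi)^2\int|\nabla w|^2$.
\end{proof}

The next lemma records two standard consequences of \eqref{eq:force}. Part (b) is the bound of \cite{KP}.

\begin{lemma}\label{lem:force}
\begin{itemize}
\item[(a)] Let $\psi(y)$, $0\le y\le h$, be a shear flow with $h\ge1$. Suppose that it satisfies the boundary conditions in \eqref{eq:psi} and the identity \eqref{eq:force}, and that it is irrotational where $\psi<\mu$. Then $h=1$ and $\psi=1-y$.
\item[(b)] A nontrivial irrotational wave, regular or extreme, has $F<\sqrt2$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The pressure is $g(h-y)$, so the flow force equals $gh^2/2+\int\psi_y^2$. Let $U$ be the surface speed. Below the surface $\psi$ is linear until it reaches the value $1$. Hence $h\ge1/U$ and $\int\psi_y^2\ge U$. The claim follows if $h=1$. If $h>1$, then $U<1$ and
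\[
\frac{1-U^2}{2g}=h-1\ge\frac{1-U}U,\qquad\text{so that}\qquad(1+U)^2>2U(1+U)\ge4g .
\]
The flow force then exceeds $1+g/2$ by at least
\[
U-1+\frac g2(h^2-1)=\frac{(1-U)^2}{8g}\big((1+U)^2-4g\big)>0,
\]
which is a contradiction.

(b) Apply \eqref{eq:force} on the axis, where $\int\psi_y^2\ge1/h$. This gives $(h-1)^2(1/h-g)\le0$, so $F^2\le h\le1+F^2/2$. If equality held throughout, $\psi_y$ would be constant on the axis and would vanish at the crest, which is impossible.
\end{proof}

\subsection{Compactness and the Stokes corner}

\begin{proposition}\label{prop:compact}
Let $\mathbf x_n$ be regular waves whose parameters converge to $(\ep_1,\ep_2)$, with $\ep_2>0$. If $\ep_1=0$, assume that $\supp\vp_{1,n}$ shrinks to the origin and that $\int\eta\vp_{1,n}\to0$. Then along a subsequence, $(\tau_n,\vt_n,\Psi_n)$ converges in $C^1_{\rm loc}(\overline\Sigma\setminus\{0,i\})$ to a wave with parameters $(\ep_1,\ep_2)$. If $\ep_1=0$, the limit has $V_1=0$ and parameters $(\ep_2,\ep_2)$. Moreover, one of the following holds.
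\begin{itemize}
\item[(i)] The limit is regular. In this case $(\rho_n,V_{2,n})$ converges in norm, and so does $V_{1,n}$ if $\ep_1>0$.
\item[(ii)] $U_n(0)\to0$, and the limit is extreme.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1: local bounds.} By Lemma \ref{lem:core}, $\supp\vp_n\subset\{\eta\le1-\delta'\}$, and there $k_n\le C$. Thus $0\le-\Delta V_n\le CV_n$, except near the origin when $\ep_1=0$. In that case $V_{1,n}\to0$ away from the origin, with all derivatives and with the weight $e^{\pi|\xi|}$. Lemma \ref{lem:conf}(b) and the local maximum principle now bound $V_n$ and $\vp_n$, with the same exception. So $q_n$ is bounded with all its derivatives.

By \eqref{eq:bern} and Lemma \ref{lem:conf}(a), $U_n(\xi)\ge c\min\{|\xi|,1\}$. Hence $\rho_n$ is bounded away from $\xi=0$. Elliptic estimates give $C^{1,1/2}$ bounds for $\tau_n$, $\vt_n$ and $\Psi_n$ outside any neighborhood of $\{0,i\}$.

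\emph{Step 2: decay.} We claim that $\tau_n(\xi,1)\to0$ as $\xi\to\infty$, uniformly in $n$. If not, translate by a sequence $\xi_n\to\infty$ along which $\tau_n(\xi_n,1)\ge c>0$, and pass to the limit. The resulting flow is bounded and monotone in $\xi$. As $\xi\to-\infty$ it tends to a shear flow of depth $h\ge e^c$, which still satisfies \eqref{eq:force}. This contradicts Lemma \ref{lem:force}(a).

By the claim and Lemma \ref{lem:conf}(b), there is $R\ge2$ such that $\vp_n=0$ and $ge^{3\tau_n(\xi,1)}\le\lambda$ for $\xi\ge R$, where $\lambda\tan2\sigma<2\sigma$. Note that $q/U^3\le e^{3\tau}$. Also $\int_0^1t\rho_n\,dt\le\int_0^1\tau_n(t,1)\,dt\le C$. Hence \eqref{eq:K} and \eqref{eq:T} give
\[
\rho_n(\xi)\le Ce^{-\pi\xi/2}+\lambda\int_R^\infty\CK(\xi-t)\rho_n(t)\,dt\qquad\text{for }\xi\ge R .
\]
Iterating, we get $\rho_n\le Ce^{-2\sigma\xi}$ for $\xi\ge R$.

If $\inf U_n(0)>0$, the bounds of Step 1 also hold near $i$, and we obtain (i).

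\emph{Step 3: the singular limit.} Suppose that $U_n(0)\to0$. Since $U_n^3\le U_n(0)^3+C|\xi|$, the limit has $U(0)=0$. Its boundary values satisfy $Y\to H$ and $\tau\to\infty$ as $\xi\to0$, so the same is true as $\zeta\to i$ within $\Sigma$. The limit inherits Lemma \ref{lem:conf} with $h=H$. By part (a) of that lemma, $Z$ extends continuously to $i$, with $Z(i)=iH$.

The limit also inherits the inequality $N\ge0$, and the lower bound for $\vt$ given by the integral in \eqref{eq:K}. The proof of Lemma \ref{lem:wave} then shows that $0<\vt<\pi$ for $\xi,\eta>0$ and that $Z$ is injective. Thus $S$ is a simple curve, smooth away from the crest. Near the crest the flow is irrotational, and $|\nabla\psi|=e^{-\tau}|\nabla\Psi|\to0$.

\emph{Step 4: the corner.} By Theorem \ref{thm:VW}, it is enough to show that $P\ge0$ near the crest. Regard $P$ and $\mathcal W:=\psi_x-i\psi_y$ as functions of $\zeta$ in a small half-disk centered at $i$. Then $\mathcal W$ is holomorphic, $P=0$ on $\eta=1$, and $-\Delta P=2|\mathcal W'|^2$. So $P$ is the sum of the Green potential of $2|\mathcal W'|^2$ and a harmonic function that is $O(1-\eta)$ near $i$.

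Suppose that $P<0$ along a sequence tending to $i$. Divide by $1-\eta$ and apply Fatou's lemma to the potential. This gives
\[
\int|\mathcal W'|^2\,\frac{1-\eta}{|\zeta-i|^2}\,d\xi\,d\eta<\infty .
\]
By the mean value inequality, $|\mathcal W'|^2\le C/r$ on $B_{r/2}(i-ir)$, and hence $|\mathcal W(i-ir)|^2\le Cr$. The Green potential at $i-ir$ is also $O(r)$. Indeed, the disk $B_{r/2}(i-ir)$ contributes $O(r)$, and outside it the Green's function is at most $Cr(1-\eta)/|\zeta-i|^2$. Therefore
\[
g\big(H-Y(i-ir)\big)=P+\tfrac12|\mathcal W|^2=O(r).
\]
This is impossible, because $Y_\eta=e^\tau\to\infty$ along the axis.
\end{proof}

\section{Waves with small vortex cores}\label{sec:small}

\subsection{Three tools}

Consider an equation of the form
\begin{equation}\label{eq:model}
-\Delta V=\vp=k\gamma_\ep(\Psi),\qquad \Psi=\Psi_0+V,\qquad V|_{\partial\Sigma}=0,
\end{equation}
where $0\le\Psi_0\le1$ and $V$ is bell-shaped and decays exponentially. Put $w:=(\Psi-\mu)_+$. Since $\gamma_\ep$ is nondecreasing, $0\le k\Gamma\le w\vp$.

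The first tool bounds the width of the core. By \eqref{eq:Gint},
\begin{equation}\label{eq:width}
2|\xi|\,V(\xi,\eta)\le\min\{\eta(1-\eta)\kappa,\ (1-\eta)I\},
\end{equation}
while $V\ge\mu-1$ on $\supp\vp$.

The second is a Pohozaev identity. Let $\bX$ be holomorphic near $\overline\Sigma$ and grow at most linearly, and view it as a vector field. Then $\dv(\frac12|\nabla V|^2\bX-(\bX\cdot\nabla V)\nabla V)=\vp\,\bX\cdot\nabla V$, and integration gives
\begin{equation}\label{eq:poh}
\frac12\int_\R(q-1)^2\im\bX(\xi+i)\,d\xi-\frac12\int_\R b^2\im\bX(\xi)\,d\xi-\int_\Sigma\vp\,\bX\cdot\nabla\Psi_0=\int_\Sigma\Gamma\dv(k\bX).
\end{equation}
Both \eqref{eq:width} and \eqref{eq:poh} hold for every regular wave, with $\Psi_0=1-\eta$.

The third tool is a local estimate.

\begin{lemma}\label{lem:log}
For each $K\ge1$ there are $R,C>1$ with the following property. Let $R\ep\le d\le1$, and let $u\ge0$ be superharmonic in $B_d(z)$. Suppose that $-\Delta u=k\gamma_\ep(u_0+u)$ in $B_\ep(z)$, where $1\le k\le K$, $0\le u_0\le1$ and $|\nabla u_0|\le2$. Then $w:=(u_0+u-\mu)_+$ satisfies $w(z)\le C/\log(d/\ep)$.
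\end{lemma}

\begin{proof}
Let $M:=\int_{B_\ep(z)}(-\Delta u)$. By the lower bound on $f$, the mean of $w$ over $B_\ep(z)$ is at most $C(M+\ep)$. The function $\tilde w:=(u_0(z)+2\ep+u-\mu)_+$ satisfies $w\le\tilde w\le w+4\ep$ and $-\Delta\tilde w\le KA\ep^{-2}\tilde w$ in this disk. So $w(z)\le C(M+\ep)$ by the local maximum principle. On the other hand,
\[
\frac M{2\pi}\log\frac d\ep\le u(z)\le\mu+w(z).
\]
The two inequalities give the result when $R$ is large.
\end{proof}

\subsection{Location of the cores}

We first show that a small core in a nearly uniform stream must lie near the bed.

\begin{lemma}[Vortices at the bed]\label{lem:bed}
Let $K\ge1$. Let $k$ be Lipschitz and bell-shaped, with $0\le k\le K$, $|k_\eta|\le Kk$, and $k\ge1$ for $|\xi|\le1$. Let $\Psi_0=1-\eta+W$, where $W\in C^1(\overline\Sigma)$ is nonnegative and bell-shaped, $W(\xi,0)=0$, and $|\nabla W|\le1/2$. If $\ep$ is small and $L:=\log(1/\ep)$, then every solution of \eqref{eq:model} satisfies
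\[
V\le C,\qquad\kappa\le C/L,\qquad I\le C/L^2,\qquad V\le(\mu-1)/2\quad\text{where }\max\{|\xi|,\eta\}\ge C/L .
\]
The constant $C$ and the bound on $\ep$ depend only on $K$, $f$ and $\mu$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:log} on the axis and use monotonicity. We obtain $w\le C$ at distance at least $R\ep$ from $\partial\Sigma$, and $w\le C/L$ at distance at least $\sqrt\ep$. Since $0\le-\Delta V\le C\ep^{-2}V$, Carleson's estimate at scale $\ep$ extends the bound $V\le C$ up to the boundary.

Take $\bX=\zeta$ and then $\bX=\zeta-i$ in \eqref{eq:poh}. In both cases $\dv(k\bX)\le Ck$, because $\xi k_\xi\le0$. The product $\bX\cdot\nabla\Psi_0$ is at most $-\eta/2$ in the first case, and at most $3/2$ in the second. Hence
\begin{equation}\label{eq:poh2}
I+\int(q-1)^2\le C\int w\vp\le C\kappa,\qquad\int b^2\le C\kappa .
\end{equation}
For $t\le1/4$, let $\kappa_t$ be the mass of $\vp$ within distance $t$ of $\partial\Sigma$. By \eqref{eq:width}, this mass lies in $|\xi|\le Ct\kappa$. So by \eqref{eq:qb}, the integral of $b+q-1$ over $|\xi|\le Ct(1+\kappa)$ is at least $c\kappa_t$. The Cauchy--Schwarz inequality and \eqref{eq:poh2} give
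\begin{equation}\label{eq:kt}
\kappa_t^2\le Ct\kappa(1+\kappa).
\end{equation}
By \eqref{eq:poh2} and the bounds on $w$, we also have
\begin{equation}\label{eq:I}
I\le C(\kappa/L+\kappa_{\sqrt\ep}).
\end{equation}
Suppose that $\kappa\ge1/L$. Then \eqref{eq:kt} gives $\kappa_{\sqrt\ep}\le C\kappa/L$, so $I\le C\kappa/L$. Half of the mass therefore lies in $\eta\le C/L$, and \eqref{eq:kt} becomes $\kappa\le C(1+\kappa)/L$. Thus $\kappa\le C/L$ in every case. Now \eqref{eq:kt} and \eqref{eq:I} give $I\le C/L^2$.

Finally, \eqref{eq:width} gives $V\le C/(L^2|\xi|)$. By \eqref{eq:Glog}, $G(\zeta,\zeta')\le CL\eta'/\eta$ when $|\zeta-\zeta'|\ge\ep^2$. As $\vp\le C\ep^{-2}$, we conclude that $V\le CLI/\eta+C\ep^2L\le C/(L\eta)+C\ep^2L$.
\end{proof}

To apply this lemma to the lower part of a wave, fix a smooth function $\theta(\eta)$ with values in $[0,1]$, equal to $1$ for $\eta\le1/2$ and to $0$ for $\eta\ge5/8$. Put $\tilde k(\xi,\eta):=k(\xi,\min\{\eta,1/2\})$. A fixed point of $\CT$ with $\Psi\le\mu$ on $\CB$ satisfies
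\begin{equation}\label{eq:lower}
-\Delta V_1=\tilde k\,\gamma_{\ep_1}(1-\eta+\theta V_2+V_1)\qquad\text{in all of }\Sigma .
\end{equation}
Indeed, the argument of $\gamma_{\ep_1}$ is at most $\Psi\le\mu$ for $1/2\le\eta\le5/8$. It is harmonic for $\eta>5/8$, so it is at most $\mu$ there as well.

Cores near the crest cannot be excluded, since $k$ may be very large there. The next lemma shows that there is nothing between them and the bed.

\begin{lemma}[Separation]\label{lem:sep}
Let $F\ge\sqrt2$ and $\mu\ge C_0F^2$. There is $\ep_0>0$ such that every regular wave with $\ep_1\le\ep_2\le\ep_0$ satisfies
\[
\Psi<\mu\ \text{ for }\tfrac14\le\eta\le\tfrac34,\qquad V_2\le\tfrac18(\mu-1)\ \text{ for }\eta\le\tfrac34,\qquad|\nabla(\theta V_2)|\le\tfrac14 .
\]
Moreover, the conclusions of Lemma \ref{lem:bed} hold for $V_1$ and $\vp_1$, with $\ep=\ep_1$.
\end{lemma}

\begin{proof}
Put $L:=\log(1/\ep_2)$ and $m:=\int\eta(1-\eta)\vp$.

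\emph{Step 1: $w\le C$ everywhere, and $w\le C/L$ for $\eta\ge\sqrt{\ep_2}$.} For $\eta\le3/4$, the weight $k$ is bounded by Lemma \ref{lem:conf}(a), and we argue as in the first paragraph of the last proof. For $\eta\ge3/4$, we apply Lemma \ref{lem:log} to $\psi$ in the physical plane, at points of $D$. The radius is $d=\min\{\delta,1/8\}$, which is at least $c/L$ by Lemma \ref{lem:core}(a).

\emph{Step 2: $m\le C/L$.} By Lemma \ref{lem:conf}(c) and \eqref{eq:width}, $|\xi|\le\min\{1,C(1-\eta)\}$ on $\supp\vp$. Since $|\nabla\tau|\le C/(1-\eta)$, it follows that
\[
|\dv(k\bX)|\le Ck\quad\text{on }\supp\vp,\qquad\text{provided that }\bX(i)=0 .
\]
The choice $\bX=\zeta-i$ in \eqref{eq:poh} gives $\int b^2\le C\kappa$. Since the core has bounded width, $\kappa\le2I+C\|b\|_{L^2}$. So $\kappa$ and $\|b\|_{L^2}$ are bounded. As in \eqref{eq:kt}, the mass in $\{\eta\le t\}$ is then at most $C\sqrt t$. By Step 1, $\int w\vp\le C/L$.

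Now choose $\bX=\zeta-\tanh(\pi\zeta/4)$, which vanishes at $i$. The harmonic function $\im\bX$ is zero on the bed and equals $1-\operatorname{sech}(\pi\xi/2)\ge0$ on $\eta=1$. Hence $\im\bX\ge c\eta(1-\eta)$ for $|\xi|\le1$, and \eqref{eq:poh} gives
\[
cm\le\int\vp\im\bX\le C\int w\vp\le C/L .
\]

\emph{Step 3: the force on the middle of the strip.} Take $\varphi\in C_c^\infty(0,1)$ with $\varphi\ge0$ and $\varphi=1$ on $[1/8,7/8]$. Integrate $\varphi(\eta)\vp\Psi_\eta=\varphi k\,\partial_\eta\Gamma$ over $\Sigma$, to get
\[
\int\varphi\vp=\int\Gamma\,\partial_\eta(\varphi k)+\frac12\iint\big[\varphi(\eta)\partial_\eta G+\varphi(\eta')\partial_{\eta'}G\big](\zeta,\zeta')\,\vp(\zeta)\vp(\zeta').
\]
By Step 1, the first term on the right is at most $Cm/L$. In the bracket, the logarithmic singularity of $G$ contributes a multiple of $(\varphi(\eta)-\varphi(\eta'))(\eta-\eta')/|\zeta-\zeta'|^2$, which is bounded. So the bracket is at most $C\eta(1-\eta)\eta'(1-\eta')$ in absolute value. Therefore
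\[
\int\varphi\vp\le C(m/L+m^2)\le C/L^2 .
\]

\emph{Step 4: conclusion.} Let $1/4\le\eta\le3/4$ if $\ep_1=\ep_2$, and let $1/2\le\eta\le3/4$ otherwise. In both cases $\vp\le C\ep_2^{-2}$ within distance $1/8$ of $\zeta$. Splitting the Green potential at distance $\ep_2^2$ from $\zeta$, we find
\[
V(\zeta)\le Cm+CL\int\varphi\vp+C\ep_2^2L\le C/L .
\]
For small $\ep_0$ it follows that $\Psi\le\mu$ on $\CB$, and that $V_2$ is harmonic and at most $C/L$ for $\eta<3/4$. This gives the bounds on $V_2$. Lemma \ref{lem:bed} now applies to \eqref{eq:lower} with $W=\theta V_2$, and the remaining claims follow.
\end{proof}

\subsection{Cancellation of the index}

Let $\CT^0(\rho,V_2)$ be the map obtained from the first and third components of $\CT$ by setting $V_1=0$ and $\vp_1=0$. It acts in the corresponding cone and does not depend on $\ep_1$.

\begin{lemma}\label{lem:cancel}
Fix $\ep_2$. Let $\CU$ be a bounded, relatively open subset of the cone of pairs $(\rho,V_2)$, such that $\CT^0$ has no fixed point on $\partial\CU$. Suppose that on $\overline\CU$, for some $c>0$,
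\[
\vt\le\pi-c,\qquad U(0)\ge c,\qquad|\nabla(\theta V_2)|\le\tfrac12,\qquad V_2\le\tfrac14(\mu-1)\ \text{ for }\eta\le\tfrac34 .
\]
For all small $\ep_1$, consider the fixed points of $\CT$ with $(\rho,V_2)\in\overline\CU$ and $\Psi\le\mu$ on $\CB$. They satisfy $(\rho,V_2)\in\CU$ and $\Psi<\mu$ on $\CB$, and they form a compact set of index $0$.
\end{lemma}

\begin{proof}
Let $\chi(\xi)$ be smooth and bell-shaped, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. For $t\in[0,1]$, define $\CT_t$ by \eqref{eq:T}, with the sources
\[
\vp_1=\chi\tilde k\gamma_{\ep_1}(1-\eta+\theta V_2+V_1),\qquad\vp_2=1_{\{\eta>1/2\}}k\gamma_{\ep_2}(1-\eta+tV_1+V_2),
\]
and with $q$ computed from $t\vp_1+\vp_2$. We consider fixed points with $(\rho,V_2)\in\overline\CU$. Lemma \ref{lem:bed} applies uniformly to their component $V_1$. By \eqref{eq:lower}, it applies as well to the fixed points in the statement.

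In both cases $\vp_1$ is supported near the origin, and $V_1\le(\mu-1)/2$ away from it. So $\Psi<\mu$ on $\CB$, the two sets of fixed points coincide at $t=1$, and $\CT_1=\CT$ in a neighborhood of them.

As $\ep_1\to0$, the function $V_1$ on $\{\eta\ge1/2\}$ and its contribution to $q$ tend to zero in the weighted norms. Hence $\|(\rho,V_2)-\CT^0(\rho,V_2)\|\to0$, uniformly in $t$. By Lemma \ref{lem:index}, the map $\mathrm{id}-\CT^0$ is proper on $\overline\CU$, so it is bounded away from zero on $\partial\CU$. For small $\ep_1$, the fixed points of the homotopy therefore stay in $\CU$ and form a compact set. It remains to compute the index of $\CT_0$.

At $t=0$, the pair $(\rho,V_2)$ solves an equation that does not involve $V_1$. Following \cite{FLN}, we add the term $s\chi$ to $\vp_1$, with $s\ge0$. For $|\xi|\le1$, a fixed point satisfies
\[
-\Delta V_1\ge A^{-1}\ep_1^{-2}(V_1-\mu)-A\ep_1^{-1}+s .
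\]
Multiply by $\phi:=\cos(\pi\xi/2)\sin\pi\eta$ and integrate over $|\xi|<1$. The left side becomes at most $\frac54\pi^2\int V_1\phi$. For small $\ep_1$ this bounds $s$, $\int V_1\phi$ and $\int(-\Delta V_1)\phi$ by constants depending on $\ep_1$. The source is bell-shaped and supported in $|\xi|\le2$, so $\int_\Sigma V_1=\frac12\int\eta(1-\eta)(-\Delta V_1)$ is bounded too. The local maximum principle then bounds $V_1$ in $L^\infty$, and hence in norm. So the index does not depend on $s$. There is no fixed point for large $s$, and the index is $0$.
\end{proof}

\section{Waves of greatest height}\label{sec:extreme}

\subsection{Existence}

\begin{proof}[Proof of Theorem \ref{thm:extreme}(i)]
Let $\ep_0$ be as in Lemma \ref{lem:sep}. Consider the regular waves whose parameters $(\ep_1,\ep_2)$ lie on the path
\[
\{(\ep,\ep):\ep\ge\ep_0\}\ \cup\ \{(\ep,\ep_0):0<\ep\le\ep_0\}.
\]
By Lemma \ref{lem:sep}, Proposition \ref{prop:compact} applies to any sequence of these waves with bounded parameters. Suppose, for a contradiction, that its alternative (ii) never occurs. Then the waves over each compact part of the path form a compact set, which lies in $\CO$ by Lemma \ref{lem:wave}.

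For $\ep_1=\ep_2$ large, Lemmas \ref{lem:core}(c) and \ref{lem:force}(b) show that $0$ is the only fixed point. By Lemma \ref{lem:index} and homotopy invariance, the total index at $(\ep_0,\ep_0)$ is $1$. By Lemma \ref{lem:sep}, all fixed points there lie in the open set
\[
\mathcal A:=\{\mathbf x\in\CO:\ \Psi<\mu\text{ on }\CB\}.
\]
Along the second part of the path, a limit of fixed points in $\mathcal A$ is admissible, so it lies in $\mathcal A$ by the same lemma. The index of $\CT$ on $\mathcal A$ is therefore $1$ at $(\ep_1,\ep_0)$, for every $\ep_1\in(0,\ep_0]$.

Let $\mathcal Z$ be the compact set of pairs $(\rho,V_2)$ such that $(\rho,0,V_2)$ is a wave with parameters $(\ep_0,\ep_0)$. Let $\CU$ be a small neighborhood of $\mathcal Z$. By Lemma \ref{lem:sep} and continuity, the inequalities assumed in Lemma \ref{lem:cancel} hold on $\overline\CU$. They imply that every fixed point of $\CT^0$ in $\overline\CU$ has $\Psi<\mu$ for $\eta\le3/4$, and hence belongs to $\mathcal Z$. So Lemma \ref{lem:cancel} applies with $\ep_2=\ep_0$.

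By Proposition \ref{prop:compact}, when $\ep_1$ is small every fixed point in $\mathcal A$ has $(\rho,V_2)\in\CU$. The index of $\CT$ on $\mathcal A$ is then $0$, which is a contradiction.

Thus some sequence converges to an extreme wave. Its vorticity is smooth and has compact support in $\Omega$, and it is nonzero by Lemma \ref{lem:force}(b). If $\ep_1<\ep_2$, put $y_*:=Y(0,1/2)$. Since $\psi(0,y_*)\le\mu$ and $\psi_x\le0$ for $x>0$, the core does not meet the line $y=y_*$. Each of its components meets the axis. So the components with parameter $\ep_1$ lie below this line, and the others lie above it.
\end{proof}

\subsection{Overhanging}

\begin{proof}[Proof of Theorem \ref{thm:extreme}(ii)]
All constants in this proof are absolute. Suppose that the wave does not overhang, so that $\vt\le\pi/2$ and $\ell$ is nonincreasing. We show that the wave is a narrow column, and then that a narrow column cannot reach the level $H$.

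\emph{Step 1: $q(2)\le C$.} Recall that $\supp\vp\subset\{|\xi|\le1\}$. The formula for $\Pi$ gives $\pi\tanh\frac\pi2\le-\Pi_\xi/\Pi\le\pi\coth\frac\pi2$ for $\xi\ge1$. Hence
\[
0.9\pi\,(q-1)\le-q'\le1.1\pi\,(q-1)\qquad\text{for }\xi\ge2 .
\]
If $q(2)\ge1+8e^{2.2\pi R}$, then $q\ge9$ on $[2,2+2R]$, and so $\rho\ge-q'/q\ge0.8\pi$ on that interval. Since $\int\CK=1$, formula \eqref{eq:K} then gives $\vt(2+R,1)>\pi/2$ once $R$ exceeds an absolute constant.

\emph{Step 2: $\ell(y)\le C_1$ for $y\ge C_1$.} The equation $\tau_\xi=-\vt_\eta$ gives $\int_2^\infty\vt(\xi,1)\,d\xi=\int_0^1\tau(2,\eta)\,d\eta$. This is at most $\pi+\log H$ by Lemma \ref{lem:conf}(a). Hence
\[
1-U(2)^3\le Cg(1+\log H),
\]
which is less than $1/2$ for large $F$. With Step 1 we get $\tau(2,1)\le C$. Integrating $\tau_\eta=\vt_\xi$ over $[2,3]\times[0,1]$ gives $\tau(3,0)\le\tau(2,1)+\pi$. By Lemma \ref{lem:conf}(a), it follows that $\tau(0,0)\le C$, and then that $\tau\le C$ on the bed and on the line $\xi=1$. Thus $|Z(1+i)|<C_1$, and the claim follows because $\ell$ is nonincreasing. From now on we assume that $H>12C_1$.

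\emph{Step 3: $\psi(0,\cdot)$ is nonincreasing on $(H/2,H)$.} We use moving planes, as in \cite{BN}. Write $\omega=\gamma(y,\psi)$. Since $\gamma_{\ep_1}\ge\gamma_{\ep_2}$, the function $\gamma$ is nonincreasing in $y$. For $H/2<t<H$, the cap $\Omega_t:=\Omega\cap\{y>t\}$ is bounded and connected, and its reflection in the line $y=t$ lies in $\Omega$. The function
\[
u_t:=\psi(x,2t-y)-\psi(x,y)
\]
is nonnegative on $\partial\Omega_t$ and positive at the crest. It satisfies $-\Delta u_t\ge c_tu_t$, with $c_t$ bounded uniformly in $t$. The maximum principle for sets of small measure gives $u_t\ge0$ for $t$ near $H$. Together with the strong maximum principle, it allows us to decrease $t$ down to $H/2$. This proves the claim.

\emph{Step 4: the contradiction.} Let $z=(0,2H/3)$ and $d=\dist(z,S)\le C_1$. Suppose that $\psi(z)\ge\mu$. By Step 3, $\psi\ge\mu$ on the vertical segment of length $d/2$ below $z$. Compare the superharmonic function $\psi$ with the harmonic measure of this segment in $B_d(z)$. We get $|\nabla\psi|\ge c\mu/C_1$ where the disk touches $S$. This is impossible when $C_0$ is large, because $U\le1$.

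So the flow is irrotational for $y>2H/3$, and \eqref{eq:grad} gives $|\nabla\psi|\le4$ on the section $y=3H/4$. The divergence theorem in the cap above that section now yields
\[
8C_1\ge\int_{S\cap\{y>3H/4\}}|\nabla\psi|\,ds\ge2\int_{3H/4}^H\sqrt{2g(H-y)}\,dy\ge cH,
\]
where we used $gH\ge1/2$. This fails for large $F$.
\end{proof}

\section{Global bifurcation}\label{sec:global}

\begin{proof}[Proof of Theorem \ref{thm:global}]
Here $\ep_1=\ep_2=\ep$. Let $\mathscr S$ be the set of pairs $(\ep,\mathbf x)$, where $\mathbf x\in\CO$ is a fixed point with $V\ne0$. Such a fixed point has $\max V>\mu-1$, so $\mathscr S$ is open and closed in the set of all fixed points. It is locally compact, and it is empty for large $\ep$ by Lemma \ref{lem:core}(c).

\emph{Small waves.} Apply Lemma \ref{lem:cancel}, taking for $\CU$ a small ball about $0$. On this ball $\|\CT^0\|\le\lambda\|(\rho,V_2)\|$ with $\lambda<1$. In the proof of the lemma, $\vp_2$ then vanishes at all the fixed points involved, so the bound on $\ep_1$ does not depend on $\ep_2$. For $\ep$ below this bound $\bar\ep$, let $\mathcal N_\ep$ be the set of fixed points with $V\ne0$, $(\rho,V_2)\in\CU$ and $\Psi<\mu$ on $\CB$.

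The set $\mathcal N_\ep\cup\{0\}$ has index $0$, so $\mathcal N_\ep$ has index $-1$. The sets $\mathcal N_\ep$, $\ep<\bar\ep$, form an open subset $\mathcal N$ of $\mathscr S$, which is compact over compact intervals of $\ep$. By Lemma \ref{lem:bed}, as $\ep\to0$ in $\mathcal N$ the core shrinks to the origin, and $\kappa$, $\|\nabla V\|_{L^2}$ and $\|\rho\|$ tend to zero.

\emph{The continuum.} Adjoin to $\mathscr S$ a point $o$, as the limit of all sequences in $\mathcal N$ with $\ep\to0$. Then form the one-point compactification $\mathscr S\cup\{o,\infty\}$. Suppose that $o$ and $\infty$ could be separated. Then $o$ would have a compact open neighborhood in $\mathscr S\cup\{o\}$, and the index of its slice at $\ep$ would not depend on $\ep$. But this slice is $\mathcal N_\ep$ for small $\ep$, and it is empty for large $\ep$. So the two points cannot be separated. Consequently there is a connected set $\mathscr C\subset\mathscr S$ whose closure contains both.

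\emph{The alternatives.} Take a sequence $(\ep_n,\mathbf x_n)$ in $\mathscr C$ that tends to $\infty$. We may assume that $\ep_n\to\ep_*\ge0$. If $\ep_*>0$, the sequence has no limit in $\mathscr S$, and Proposition \ref{prop:compact} gives (i).

Suppose that $\ep_*=0$ and that (ii) fails along every subsequence. By Lemma \ref{lem:core}(b), $\supp\vp_n\subset\{\eta\le1-\delta'\}$. By Lemma \ref{lem:conf}(a), we can apply Lemma \ref{lem:bed} to $V_n$, with $W=0$ and with the weight $k_n(\xi,\min\{\eta,1-\delta'\})$. So the core shrinks to the origin, $I_n\to0$, and $V_{2,n}=0$ for large $n$. We may then regard $\mathbf x_n$ as a wave with parameters $(\ep_n,1)$. By Proposition \ref{prop:compact}, a subsequence converges to an irrotational wave.

If this limit were trivial, we would have $\|\rho_n\|\to0$ and hence $\mathbf x_n\in\mathcal N_{\ep_n}$. The subsequence would then tend to $o$ rather than to $\infty$. So the limit is nontrivial, and (iii) holds by Lemma \ref{lem:force}(b).
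\end{proof}

\appendix
\section{Quoted results}

\noindent{\bf The Green's function.}
The kernel $G(\zeta,\zeta')$ of the strip is a bell-shaped function of $\xi-\xi'$. It satisfies
\begin{gather}
\int_\R G(s+i\eta,\zeta')\,ds=\min\{\eta,\eta'\}\,(1-\max\{\eta,\eta'\}),\label{eq:Gint}\\
G(\zeta,\zeta')\le\frac1{4\pi}\log\Big(1+\frac{4\eta\eta'}{|\zeta-\zeta'|^2}\Big),\label{eq:Glog}\\
\int_{\xi-1}^\xi G(s+i\eta,\zeta')\,ds\le Ce^{-\pi|\xi-\xi'|}\sin\pi\eta'\le C'\,\Pi(\xi-\xi',\eta').\label{eq:Gavg}
\end{gather}
The first formula is the Green's function of an interval, and the second follows by comparison with the half-plane. The third follows from the first when $|\xi-\xi'|\le2$, and from the sine series of $G$ otherwise.

\medskip
\noindent{\bf The fixed point index \cite{Nu}.}
Let $\mathcal P$ be a closed convex subset of a Banach space. Consider a continuous map from a relatively open subset of $\mathcal P$ into $\mathcal P$ that is locally the sum of a compact map and a contraction. Each compact, relatively open subset of its fixed point set has an integer index. The index is additive, it is $0$ for the empty set, and it is $1$ for the fixed point of a constant map. For a homotopy of such maps, the slices of a compact, relatively open set of solutions all have the same index.

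\medskip
\noindent{\bf Connectivity \cite{Al}.}
Suppose that no open and closed subset of a compact metric space contains exactly one of two given points. Then the complement of these points has a connected subset whose closure contains both.

\medskip
\noindent{\bf The Stokes conjecture.}
We use the following special case of a theorem of Varvaruca and Weiss.

\begin{theorem}[{\cite[Theorem A]{VW}}]\label{thm:VW}
Let $\psi\ge0$ be continuous and in $W^{1,2}$ near $(0,H)$. Suppose that it vanishes for $y\ge H$ and is harmonic in $\{\psi>0\}$. Suppose that $\partial\{\psi>0\}$ contains $(0,H)$ and is smooth in $\{y<H\}$, with $|\nabla\psi|^2=2g(H-y)$ there. Assume also that $|\nabla\psi|^2\le2g(H-y)$ in $\{\psi>0\}$, and that $\{\psi=0\}$ has locally finitely many components. Then the blow-up of $\psi$ at $(0,H)$ is the Stokes corner flow. Near this point the free boundary consists of two $C^1$ graphs, which meet at an angle of $120^\circ$.
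\end{theorem}

\subsection*{Notation}
\begin{itemize}
\item $g=F^{-2}$; $H=1+F^2/2$ is the stagnation level; $h$ is the height of the crest; $\ell(y)$ is the half-width of the fluid at height $y$.
\item $D=\{\psi>\mu\}$ is the core, $\delta=\dist(D,S)$, and $w=(\Psi-\mu)_+$.
\item $Z'=e^{\tau-i\vt}$, $k=|Z'|^2$, $\rho=\vt_\eta(\cdot,1)$, and $U$ is the speed on the surface.
\item $\Psi=\psi\circ Z=1-\eta+V$, $\vp=-\Delta V$, $\kappa=\int\vp$, and $I=\int\eta\vp$.
\item $q=-\Psi_\eta(\cdot,1)$, $b=V_\eta(\cdot,0)$, and $\CB=\R\times[3/8,5/8]$.
\end{itemize}

\end{document}
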